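# Green currents of holomorphic correspondences: sharp regularity and equidistribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a holomorphic correspondence on a compact Kähler manifold, with holomorphic adjoint and simple action on cohomology. We prove that the normalized graphs of $f^n$ converge exponentially fast to the product of the Green currents, at the optimal rate and with no hypothesis on local multiplicities. In terms of an asymptotic Łojasiewicz exponent, we find the optimal log-Hölder exponent of Green currents, and the optimal threshold below which all positive closed currents equidistribute. For endomorphisms of projective manifolds, no threshold is needed for subvarieties that meet finitely many periodic subvarieties properly. On $\mathbb P^k$ this proves, in every codimension, the conjecture of Dinh and Sibony on the equidistribution of Zariski generic subvarieties.

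## 1. Introduction

Green currents arise as normalized limits of pullbacks of smooth forms under the iterates of a holomorphic dynamical system. Their regularity, and the speed at which singular currents converge to them, govern much of the ergodic theory of the system. See [DS09] for endomorphisms of projective spaces and [DS10a, DS10b, BBR26] for automorphisms.

For holomorphic correspondences, Dinh, Nguyên and Vu [DNV18] constructed the main Green currents and proved the convergence of the graphs of the iterates, without a rate. Non-pluripolar products are treated in [AV24], and almost every hyperplane section of a surface in [LV26b]. Luo and Vergamini [LV26a] proved that Green currents have log-Hölder super-potentials, and obtained exponential equidistribution when the local multiplicities are small. We improve both of their main theorems.

Throughout, $f$ is a holomorphic correspondence on a connected compact Kähler manifold $(X,\omega)$ of dimension $k$, with dynamical degrees $d_0,\dots,d_k$. The image $f(x)$ is an unordered $d_0$-tuple. Let $\ell_1(f)$ be the infimum of the $\ell\ge1$ for which there is $C$ such that, for all $x,x'$, the points of $f(x)$ and $f(x')$ can be matched at distance at most $C\operatorname{dist}(x,x')^{1/\ell}$. This quantity is submultiplicative, and we set
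$$\ell(f):=\lim_{n\to\infty}\ell_1(f^n)^{1/n}.$$
By [DS08, Lemma 4.3], $1\le\ell(f)\le\ell_1(f)\le\rho(f)$, where $\rho(f)$ is the maximal local multiplicity of the first projection of the graph. The remaining notation is recalled in Section 2.

**Theorem 1.1.** *Suppose that $d_{q-1}<d_q$. The super-potential of every Green current $T_c$ of order $q$ is $\log^r$-continuous for all*
$$0<r<\frac{\log(d_q/d_{q-1})}{\log\ell(f)},$$
*the bound being $+\infty$ when $\ell(f)=1$.*

In [LV26a] the denominator is $2\log(25k(4\rho(f))^q)$; see also [DW23] for $q=k$. Example 6.1 shows that our bound cannot be increased, in any dimension or bidegree. In particular, Hölder continuity fails in general.

Suppose now that $f^{-1}$ is holomorphic and that the action on cohomology is *simple*. This means that some $d_q$ exceeds all the other degrees, and is a simple eigenvalue on $H^{q,q}$ and the only one of maximal modulus. Let $d_*<d_q$ be the maximum of the other degrees and of the moduli of the other eigenvalues on $H^{q,q}$. Let $T^+$ and $T^-$ be the main Green currents of $f$ and $f^{-1}$, normalized by $\{T^+\}\smile\{T^-\}=1$. Denote by $\Gamma_n$ the graph of $f^n$.

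**Theorem 1.2.** *Suppose that $f^{-1}$ is holomorphic and that the action of $f$ on cohomology is simple, with main degree $d_q$.*

1. *If $q\geq1$ and $\ell(f^{-1})<d_q/d_{q-1}$, then for every $\theta>\max\{\ell(f^{-1})d_{q-1},d_*\}$ there is $C$ such that, for all $S\in\mathcal D_q$ and $n\geq 0$,*
$$\big\|d_q^{-n}(f^n)^*S-(\{S\}\smile\{T^-\})\,T^+\big\|_{-2}\le C(\theta/d_q)^n\|S\|_*.$$
2. *With no further assumption, for every $\theta>d_*$ there is $C$ such that*
$$\big\|d_q^{-n}[\Gamma_n]-T^+\otimes T^-\big\|_{-2}\le C(\theta/d_q)^{n/2}.$$

In [LV26a], part (1) requires $25k(4\rho(f^{-1}))^{k-q+1}<d_q/d_{q-1}$, and part (2) requires the same condition for $(f,f^{-1})$. Passing to iterates removes the numerical factors, but not the power of the multiplicity. Exponential convergence of graphs was known without such a condition for automorphisms [DS10b] and on Riemann surfaces [Luo25]. The threshold in (1) and the rate in (2) are optimal, see Examples 6.2 and 6.3. Corollary 4.2 gives a version of (1) in every bidegree, without simple action.

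Beyond the threshold some currents may fail to equidistribute. For single-valued maps, generic subvarieties still do. We say that $H$, of pure codimension $q$, meets an irreducible subvariety $E$ *properly* if $H\cap E$ is empty or has dimension $\dim E-q$.

**Theorem 1.3.** *Let $f$ be a surjective endomorphism of a projective manifold $X$, and let $\lambda>1$. There is a finite family $\mathcal F$ of irreducible periodic subvarieties with the following property. If $H$ has pure codimension $q\ge1$ and meets every member of $\mathcal F$ properly, and $\alpha_H$ is the harmonic form cohomologous to $[H]$, then*
$$\|(f^n)^*([H]-\alpha_H)\|_{-2}\le C_H(\lambda d_{q-1})^n.$$
*In particular, if $X=\mathbb P^k$ and $f$ has algebraic degree $d\ge2$ and Green $(1,1)$-current $T$, then*
$$\|d^{-qn}(f^n)^*[H]-\deg(H)\,T^q\|_{-2}\le C_H(\lambda/d)^n.$$

On $\mathbb P^k$ the condition on $H$ is Zariski open, and it is dense by Kleiman's transversality theorem. So Theorem 1.3 proves [DS11, Conjecture 3.1]. By interpolation, it also proves the stronger statement with prescribed rate formulated right after that conjecture. This was known for points [DS10c], for hypersurfaces [Taf11] and for generic maps [DS09]. In intermediate codimension, Ahn [Ahn16, Ahn24] treats currents that are smooth near an invariant subvariety, which for $[H]$ means that $H$ avoids it. We do not prove the further expectation of [DS08, DS11] that totally invariant subvarieties suffice for $\mathcal F$.

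All three proofs estimate an energy on the blow-up of the diagonal, in the framework of [DS10a, DNV18]. For Theorems 1.1 and 1.2(1), we regularize all the factors of $((f^n)^*\omega)^p$ at once, which keeps the Hölder exponent proportional to that of $f^n$. For Theorem 1.2(2), we cut orbits in the middle, as in [D05b, DS10b], and use that the energy grows at a cohomological rate. Theorem 1.3 rests on a Łojasiewicz inequality for the iterates, Theorem 5.1; the need for such an inequality is pointed out in [DS11]. Induction over invariant subvarieties comes from [DS08, Taf11]. The new step is a degree argument that carries the inequality from an invariant subvariety to a neighbourhood of it.

## 2. Preliminaries

### 2.1. Currents and super-potentials

Positivity is meant in the strong sense, $dd^c\log|z|=\delta_0$, and distances are scaled so that diameters are at most 1. Implicit constants in $\lesssim$ do not depend on $n$ or on the currents involved. We write $a_n\preceq b^n$ if $a_n\lesssim b'^n$ for every $b'>b$.

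Let $\mathcal C_q$ be the cone of positive closed $(q,q)$-currents, $\mathcal D_q$ its real span, and $\mathcal D_q^0$ the subspace of exact currents. The norm $\|S\|_*$ is the least total mass $\|S^+\|+\|S^-\|$ of a decomposition $S=S^+-S^-$ with $S^\pm\in\mathcal C_q$. The norm $\|S\|_{-2}$ is dual to the $\mathcal C^2$ norm. Continuity on $\mathcal D_q$ refers to weak convergence with bounded $*$-norm. We use the following regularization theorem [DS04; DS10a, Theorem 2.4.4].

**(R)** Every $S\in\mathcal C_q$ is a weak limit of forms $S_j^+-S_j^-$, with $S_j^\pm\in\mathcal C_q$ smooth and $\|S^\pm_j\|\lesssim\|S\|$.

Let $\alpha_S$ be the harmonic form cohomologous to $S\in\mathcal D_q$. The *super-potential* of $S$ is defined on smooth exact forms by
$$\mathcal U_S(dd^c\varphi):=\langle S-\alpha_S,\varphi\rangle.$$
It is *continuous* if it extends continuously to $\mathcal D^0_{k-q+1}$. It is *$\log^r$-continuous* if moreover $|\mathcal U_S(R)|\le C(1+|\log\|R\|_{-2}|)^{-r}$ for $\|R\|_*\le1$. These properties do not depend on the harmonic normalization.

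### 2.2. Holomorphic correspondences

The graph $\Gamma$ of $f$ is an effective $k$-cycle in $X\times X$. Each of its components is mapped onto $X$ by both projections $\pi_1,\pi_2$, and $\pi_1$ is finite on $\Gamma$. Exchanging the factors gives the adjoint $f^{-1}$. For a smooth form $\varphi$, the currents $f^*\varphi=(\pi_1)_*(\pi_2^*\varphi\wedge[\Gamma])$ and $f_*\varphi=(f^{-1})^*\varphi$ have $L^1$ coefficients. On a Zariski open set they are sums over local branches.

We identify cohomology classes with harmonic forms and write $M$ for the action of $f^*$ on them. Thus $d_q$ is the spectral radius of $M$ on $H^{q,q}$, and $d_q(f^{-1})=d_{k-q}$. We use two facts from [DNV18, §4]; see also [LV26a, §2.2 and Appendix A].

- The operator $f_*$ extends continuously to each $\mathcal D_q$. It preserves positivity and is compatible with cohomology and iteration. If $f^{-1}$ is holomorphic, the same holds for $f^*$.
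- The operator $f^*$ acts on currents with continuous super-potentials, compatibly with iteration. For exact such $W$, we have $\mathcal U_{f^*W}=\mathcal U_W\circ f_*$.

For a harmonic $(q,q)$-form $\alpha$, telescoping gives
$$\mathcal U_{(f^n)^*\alpha}=\sum_{l=0}^{n-1}\mathcal U_{f^*M^{n-1-l}\alpha}\circ(f^l)_*.\tag{2.1}$$
Continuous super-potentials are bounded on $*$-bounded sets, and masses are cohomological. Hence
$$|\mathcal U_{f^*\alpha}((f^l)_*R)|\preceq d_{q-1}^l\|\alpha\|\,\|R\|_*\qquad\text{for }R\in\mathcal D^0_{k-q+1}.\tag{2.2}$$

Suppose $d_{q-1}<d_q$. The dominant eigenspace $F\subset H^{q,q}(X,\mathbb R)$ is the real part of the span of the eigenvectors of the largest Jordan blocks with eigenvalue of modulus $d_q$. For $c\in F$, the classes $c_l:=(M|_F)^{-l-1}c$ have norm $\lesssim d_q^{-l}$. The Green current $T_c$ of [LV26a, §3.1] has class $c$ and continuous super-potential
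$$\mathcal U_{T_c}=\sum_{l\ge0}\mathcal U_{f^*c_l}\circ(f^l)_*.\tag{2.3}$$

Finally, for $L>\ell(f)$ there is $A$ such that, for all $n$, the tuples $f^n(x)$ and $f^n(x')$ can be matched at distance at most
$$A\operatorname{dist}(x,x')^{1/(AL^n)}.\tag{2.4}$$
Indeed, some $f^N$ is Hölder with exponent $\kappa=L^{-N}<1$ and constant $C\ge1$. Its $i$-th iterate is then Hölder with exponent $\kappa^i$ and constant $C^{1/(1-\kappa)}$.

### 2.3. The kernel of the diagonal

Let $\Pi:Y\to X\times X$ be the blow-up of the diagonal $\Delta$, with exceptional divisor $D$. The maps $\Pi_i=\pi_i\circ\Pi$ are submersions. Fix a function $u\le-1$ with $dd^cu=[D]-\Theta$, where $\Theta$ is smooth, and a Kähler form $\Omega\ge\Theta$ on $Y$. Choose both symmetric in the two factors. We have $u=\log\operatorname{dist}(x,y)+O(1)$.

Let $\alpha_\Delta$ be the harmonic form of class $\{\Delta\}$ for the product metric. By [BGS94], see also [DS10a, §2.4], there are smooth real $(k-1,k-1)$-forms $\eta,\eta'$ on $Y$, with $\eta$ closed, such that
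$$\Pi_*(\eta\wedge[D])=[\Delta],\qquad dd^c\eta'=\Theta\wedge\eta-\Pi^*\alpha_\Delta.$$
Put $K:=u\eta+\eta'$, so that $\pm K\lesssim|u|\Omega^{k-1}$. We identify $Y\setminus D$ with $(X\times X)\setminus\Delta$.

Let $p+q=k+1$. For $S\in\mathcal C_q$ and $Q\in\mathcal C_p$, define a positive measure on $(X\times X)\setminus\Delta$ and its energies by
$$\sigma(S,Q):=\Omega^{k-1}\wedge(S\otimes Q),\qquad\mathcal E_t(S,Q):=\int_{\{u<-t\}}|u|\,d\sigma(S,Q),\qquad\mathcal E:=\mathcal E_0.$$
The energies and the mass of $\sigma$ are symmetric, monotone, and lower semicontinuous in $S$. In (R), every limit of the $S_j^+$ dominates $S$. So *a bound by $A\|S\|$ for one of these quantities need only be proved for smooth $S$*, at the cost of a fixed factor. For smooth $S$, a cohomological computation on $Y$ bounds the mass of $\sigma(S,Q)$ by $C\|S\|\|Q\|$. Hence, in general,
$$\mathcal E(S,Q)\lesssim t\|S\|\|Q\|+\mathcal E_t(S,Q).\tag{2.5}$$

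For smooth closed $S$, the fibre integrals
$$U_S:=(\Pi_2)_*(K\wedge\Pi_1^*S),\qquad V_S:=(\Pi_2)_*(|u|\Omega^{k-1}\wedge\Pi_1^*S)$$
are smooth, as one sees in local coordinates $(y,x-y)$. We have $dd^cU_S=S-\alpha_S$ and, for positive $S$, $\mathcal E(S,Q)=\langle Q,V_S\rangle$.

Fix a smooth function $0\le\chi\le1$, equal to 0 on $(-\infty,-1]$ and to 1 on $[0,\infty)$. The form $K_t:=\chi(u+t)K$ is smooth on $X\times X$, with $\mathcal C^2$ norm $\lesssim e^{Ct}$. If $S=S^+-S^-$ is smooth, $S^\pm\in\mathcal C_q$ and $\pm W\le Q$, then
$$|\langle W,U_S\rangle-\langle S\otimes W,K_t\rangle|\lesssim\mathcal E_t(S^++S^-,Q).\tag{2.6}$$

## 3. Regularity of Green currents

The next estimate is used in the proofs of all three theorems.

**Proposition 3.1.** *For $L>\ell(f)$ there is $A$ such that, for all $n,t\ge0$, $1\le p\le k$ and $S\in\mathcal C_{k+1-p}$,*
$$\mathcal E_t(S,(f^n)^*\omega^p)\le A^{n+1}e^{-t/(AL^n)}\|S\|.$$

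*Proof.* We may assume that $S$ is smooth.

*Step 1: a potential of $(f^n)^*\omega$.* If $\alpha=dd^c\varrho$ near the finite set $f(x_0)$, then $\sum_{y\in f(x)}\varrho(y)$ is a Hölder continuous potential of $f^*\alpha$ near $x_0$. So for harmonic $(1,1)$-forms we can write $f^*\alpha=M\alpha+dd^cw_\alpha$, with $w_\alpha$ Hölder continuous and linear in $\alpha$. Then
$$(f^n)^*\omega=M^n\omega+dd^cv,\qquad v(x):=\sum_{l<n}\sum_{y\in f^l(x)}w_{M^{n-1-l}\omega}(y).$$
This identity holds where all branches are holomorphic. It extends to $X$ because both sides have continuous local potentials. By (2.4), there is $C$ such that, with $B:=C^{n+1}$ and $\gamma:=1/(CL^n)\le 1$,
$$\pm M^n\omega\le B\omega,\qquad|v(x)-v(x')|\le B\operatorname{dist}(x,x')^\gamma.$$

*Step 2: regularization.* For $0<\varepsilon\le\varepsilon_0(X)$ there is a smooth function $v'$ with
$$|v-v'|\lesssim B\varepsilon^\gamma,\qquad-CB\omega\le dd^cv'\le CB\varepsilon^{-2}\omega.$$
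We use Richberg's gluing. Take finitely many functions $0\le\chi_i\le1$, compactly supported in coordinate balls, such that the sets $\{\chi_i=1\}$ cover $X$. Let $v_i$ be the convolution of $v$ at scale $\varepsilon$ in the $i$-th chart, and put $\delta:=C_0B\varepsilon^\gamma$ with $C_0$ large. Then $|v_i-v|\le\delta$ and $dd^cv_i\ge-CB\omega$. The first and second derivatives of $v_i$ are $O(\delta/\varepsilon)$ and $O(\delta/\varepsilon^2)$.

Let $v'$ be the regularized maximum, with parameter $\delta$, of the functions $v_i+5\delta\chi_i$ [Dem, Lemma I.5.18]. Near the boundary of its ball, the $i$-th function is at least $3\delta$ below the maximum, so it does not contribute. Hence $v'$ is smooth. The lower bound on $dd^cv'$ follows from convexity. The upper bound holds because the regularized maximum has second derivatives $O(1/\delta)$.

*Step 3: comparison.* For $C_1$ large, the currents
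$$\beta:=M^n\omega+C_1B\omega+dd^cv,\qquad\beta':=M^n\omega+C_1B\omega+dd^cv'$$
are positive, and $\beta'\lesssim B\varepsilon^{-2}\omega$. Expanding the power of a sum over branches gives $(f^n)^*\omega^p\le((f^n)^*\omega)^p\le\beta^p$, as in [LV26a, §2.2]. Moreover,
$$\beta^p-\beta'^p=dd^c\big((v-v')G\big),\qquad G:=\sum_{i<p}\beta^i\wedge\beta'^{p-1-i},$$
and $G$ is positive and closed, of mass $\lesssim B^{p-1}$.

Fix a smooth convex function $\phi$ with $\phi(s)=\max(s,0)$ for $|s|\ge1$, and put $u_t:=\phi(u+t)-t$. These functions are smooth, satisfy $dd^cu_t\ge-\Omega$ and $u_t\ge-t$, and decrease to $u$. For $s>t$, consider the smooth positive form
$$\Psi:=(\Pi_2)_*\big((u_t-u_s)\Omega^{k-1}\wedge\Pi_1^*S\big).$$
Write $dd^c(u_t-u_s)=(dd^cu_t+\Omega)-(dd^cu_s+\Omega)$. This shows that $dd^c\Psi$ is a difference of smooth positive closed forms of mass $\lesssim\|S\|$. Integration by parts gives
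$$|\langle\beta^p-\beta'^p,\Psi\rangle|\lesssim B^p\varepsilon^\gamma\|S\|.$$
The integral of $u_t-u$ on each fibre of $\Pi_1$ is $O(e^{-t})$. Hence
$$\langle\beta'^p,\Psi\rangle\lesssim B^p\varepsilon^{-2p}e^{-t}\|S\|.$$
Take $\varepsilon=\varepsilon_0e^{-t/(2k+1)}$ and let $s\to\infty$. We obtain
$$\int(u_t-u)\,d\sigma(S,\beta^p)\lesssim B^pe^{-\gamma t/(2k+1)}\|S\|.$$
Since $|u|\le2(u_t-u)$ on $\{u<-2t\}$, the proposition follows. ∎

*Proof of Theorem 1.1.* We split the series (2.3) as in [DW23, LV26a]. Choose $d_{q-1}<\delta<d_q$ and $\ell(f)<L<L'$ with $r\le\log(d_q/\delta)/\log L'$. By (R) and continuity, it suffices to treat smooth $R\in\mathcal D^0_{k-q+1}$ with $\|R\|_*\le1$. Put $\xi:=\|R\|_{-2}$.

The $l$-th term of (2.3) is $\langle W_l,U_R\rangle$, where $W_l:=(f^{l+1})^*c_l-(f^l)^*Mc_l$ is exact. By (2.2), this term is $O((\delta/d_q)^l)$. In particular, we may assume that $\xi$ is small.

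We also have $\pm W_l\lesssim(f^{l+1})^*\omega^q+(f^l)^*\omega^q$. So (2.6) and Proposition 3.1 give
$$|\langle W_l,U_R\rangle|\le C^{l+1}\big(e^{Ct}\xi+e^{-t/(CL^l)}\big).$$
With $t=|\log\xi|/(2C)$ and a larger $C$, this is at most $C^{l+1}\exp(-|\log\xi|/(CL^l))$.

Define $N$ by $L'^N\le|\log\xi|<L'^{N+1}$. Use the last bound for $l<N$ and the first one for $l\ge N$. Then
$$|\mathcal U_{T_c}(R)|\lesssim NC^N\exp\big(-(L'/L)^N/C\big)+(\delta/d_q)^N\lesssim(\delta/d_q)^N\lesssim|\log\xi|^{-r}.\qquad∎$$

## 4. Equidistribution of currents and graphs

In this section $f^{-1}$ is holomorphic.

### 4.1. Pullbacks of currents

**Lemma 4.1.** *For $S\in\mathcal C_q$ and $p=k+1-q$, we have*
$$\|(f^n)^*(S-\alpha_S)\|_{-2}\lesssim\mathcal E(S,(f^n)_*\omega^p).$$

*Proof.* Let $\|\varphi\|_{\mathcal C^2}\le1$, and put $W:=(f^n)_*dd^c\varphi$ and $Q:=(f^n)_*\omega^p$. Then $\pm W\lesssim Q$. Let $S_j=S_j^+-S_j^-$ be as in (R). Stokes' formula on $\Gamma_n$ gives
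$$\langle(f^n)^*(S_j-\alpha_{S_j}),\varphi\rangle=\langle W,U_{S_j}\rangle.$$
By (2.6) and Proposition 3.1 for $f^{-1}$, this differs from $\langle S_j\otimes W,K_t\rangle$ by a quantity that tends to 0 as $t\to\infty$, uniformly in $j$. Let $j\to\infty$, use $|\langle S\otimes W,K_t\rangle|\lesssim\mathcal E(S,Q)$, and let $t\to\infty$. ∎

**Corollary 4.2.** *For $1\le q\le k$ and $S\in\mathcal D_q^0$, we have*
$$\|(f^n)^*S\|_{-2}\preceq\big(\ell(f^{-1})\,d_{q-1}\big)^n\|S\|_*.$$

*Proof.* Write $S=(S^+-\alpha_{S^+})-(S^--\alpha_{S^-})$ and apply Lemma 4.1 to $S^\pm$. Let $L>\ell(f^{-1})$ and take $t=C(n+1)L^n$ in (2.5). The first term is controlled by $\|(f^n)_*\omega^p\|\preceq d_{q-1}^n$. By Proposition 3.1, the second decays at any prescribed exponential rate when $C$ is large. ∎

*Proof of Theorem 1.2(1).* For a harmonic $(q,q)$-form $\alpha$, we claim that
$$\|(f^n)^*\alpha-d_q^n\langle T^-,\alpha\rangle T^+\|_{-2}\preceq d_*^n\|\alpha\|.\tag{4.1}$$
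If $\langle T^-,\alpha\rangle=0$, then $\|M^n\alpha\|\preceq d_*^n\|\alpha\|$, and the claim follows from (2.1) and (2.2). If $\alpha=\alpha_{T^+}$, then (2.1) is $d_q^n$ times a partial sum of (2.3), and (2.2) bounds the remainder. For $q=0$ the claim is trivial. Now apply (4.1) to $\alpha_S$ and Corollary 4.2 to $S-\alpha_S$. ∎

### 4.2. Graphs

The next bound does not involve multiplicities.

**Lemma 4.3.** *For $1\le j\le k$ and $S\in\mathcal C_{k+1-j}$, we have*
$$\mathcal E(S,(f^n)^*\omega^j)\preceq\max(d_{j-1},d_j)^n\|S\|.$$

*Proof.* We may assume that $S$ is smooth. The positive form $V_S$ has mass $\mathcal E(S,\omega^j)\lesssim\|S\|$. The form
$$dd^cV_S=(\Pi_2)_*\big((\Theta-[D])\wedge\Omega^{k-1}\wedge\Pi_1^*S\big)$$
has $*$-norm $\lesssim\|S\|$. Since $\omega^j$ is harmonic,
$$\mathcal E(S,(f^n)^*\omega^j)=\langle M^n\omega^j,V_S\rangle+\mathcal U_{(f^n)^*\omega^j}(dd^cV_S).$$
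We conclude by (2.1) and (2.2). ∎

By the Künneth formula, $\alpha_\Delta=\sum_i\alpha_i\otimes\alpha_i'$. Here $(\alpha_i)$ is a basis of harmonic forms of pure bidegrees, and $(\alpha_i')$ is the dual basis, up to signs in odd degree.

**Proposition 4.4.** *For $n=a+b$, we have*
$$\Big\|[\Gamma_n]-\sum_i(f^a)^*\alpha_i\otimes(f^b)_*\alpha_i'\Big\|_{-2}\lesssim\sum_{j=1}^k\mathcal E\big((f^a)_*\omega^{k+1-j},(f^b)^*\omega^j\big).$$

*Proof.* Consider the cycle $Z:=\Gamma_a\times\Gamma_b$ in $X^4$, with coordinates $(x,y,y',z)$. Let $P=(y,y')$ and $P'=(x,z)$. Since $f$ and $f^{-1}$ are holomorphic, $P$ is finite and surjective on each component of $Z$. Let $\widehat Z$ be the strict transform of $Z$ in $X\times Y\times X$. The Poincaré–Lelong formula on $\widehat Z$ gives
$$dd^c(K\wedge[\widehat Z])=\eta\wedge[\widehat Z\cdot D]-\Pi^*\alpha_\Delta\wedge[\widehat Z].$$

Let $J$ be the image of $\eta\wedge[\widehat Z\cdot D]$ in $X^4$. It is closed, of order 0 and of bidimension $(k,k)$. It is supported on $Z\cap\{y=y'\}$, which is finite over $\Delta$. By the support theorem, $J$ is a combination of the $k$-dimensional components of this set, and each of them dominates $\Delta$.

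Near a generic point of $\Delta$, the map $P$ is an unramified covering on each component of $Z$. There $J$ is the sum over the sheets of the pullbacks of $\Pi_*(\eta\wedge[D])=[\Delta]$. Hence $P'_*J=[\Gamma_n]$, by the definition of composition.

So the current in the statement, evaluated on a test form $\Phi$, equals $\int_ZP^*K\wedge P'^*dd^c\Phi$. Now use
$$\pm K\lesssim|u|\Omega^{k-1},\qquad\pm dd^c\Phi\lesssim\|\Phi\|_{\mathcal C^2}\sum_{j=1}^k\omega^{k+1-j}\otimes\omega^j,$$
and push forward by $P$. ∎

*Proof of Theorem 1.2(2).* Take $a=\lfloor n/2\rfloor$ and $b=n-a$. We show that every error term is $\preceq(d_*d_q)^{n/2}$.

Consider the $j$-th energy in Proposition 4.4. If $j\ne q+1$, its first argument has mass $\preceq d_{j-1}^a\le d_*^a$. Lemma 4.3 then bounds the energy by $d_*^ad_q^b$, in the sense of $\preceq$. If $j=q+1$, its second argument has mass $\preceq d_*^b$. Lemma 4.3 for $f^{-1}$ then gives the bound $d_q^ad_*^b$.

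Let $\alpha_i$ have bidegree $(r,s)$. We use the Cauchy–Schwarz argument of [D05a]. Locally on $\Gamma_a$, the pairing of $(f^a)^*\alpha_i$ with a bounded test form is a sum of integrals of bounded multiples of
$$(dy_I\wedge dx_{I'})\wedge\overline{(dy_J\wedge dx_{J'})},\qquad|I|=k-|I'|=r,\quad|J|=k-|J'|=s.$$
So $(f^a)^*\alpha_i$ has mass
$$\lesssim\|(f^a)^*\omega^r\|^{1/2}\|(f^a)^*\omega^s\|^{1/2}\preceq(d_rd_s)^{a/2}.$$
Likewise, $(f^b)_*\alpha_i'$ has mass $\preceq(d_rd_s)^{b/2}$. The terms with $(r,s)\ne(q,q)$ are therefore $\preceq(d_*d_q)^{n/2}$.

For the terms of bidegree $(q,q)$, note that the norm $\|\cdot\|_{-2}$ of a tensor product is bounded by that of one factor times the mass of the other. By (4.1) and the identity $\sum\langle T^-,\alpha_i\rangle\alpha_i'=\alpha_{T^-}$, their sum is
$$d_q^a\,T^+\otimes(f^b)_*\alpha_{T^-}$$
up to an error $\preceq d_*^ad_q^b$. By (4.1) for $f^{-1}$, this is $d_q^n\,T^+\otimes T^-$ up to an error $\preceq d_q^ad_*^b$. ∎

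## 5. A Łojasiewicz inequality for the iterates

### 5.1. Statement and first lemmas

Varieties are now projective and reduced. Each carries the chordal distance of a fixed embedding, with $\operatorname{dist}(x,\varnothing)=1$. Morphisms are then Lipschitz and semialgebraic. We use two standard tools.

- *Łojasiewicz's inequality* [BCR, §2.6]. Let $\varphi,\varphi'$ be continuous semialgebraic functions on a compact semialgebraic set. If $\varphi'$ vanishes wherever $\varphi$ does, then $|\varphi'|^C\le C|\varphi|$ for some $C$.
- *Lelong's inequalities* [Dem, Ch. III]. In a ball of radius $\tau$, a positive closed current of bidimension $(w,w)$ has mass $\lesssim\tau^{2w}$ times its total mass. A subvariety of pure dimension $w$ through the centre has volume $\gtrsim\tau^{2w}$ there.

Let $V$ be a normal variety of pure dimension $m$, possibly disconnected, and let $f:V\to V$ be a finite surjective morphism. Let $h=(h_1,\dots,h_q)$, with $q\geq1$, be sections of an ample and globally generated line bundle $\mathcal L$. Fix a Fubini–Study metric on $\mathcal L$ with $|h|\le1$.

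A *test family* is a finite family $\mathcal F$ of irreducible periodic subvarieties. We call $h$ *$\mathcal F$-proper* if, for each $E\in\mathcal F$, the set $E\cap\{h=0\}$ is empty or of dimension $\dim E-q$. Put
$$Z_n:=\{h\circ f^n=0\},\qquad s_n(x):=1-\log\operatorname{dist}(x,Z_n),\qquad\Lambda_n(x):=\frac{-\log|h(f^nx)|}{s_n(x)},$$
with $\Lambda_n=0$ on $Z_n$. Thus $|h(f^nx)|=(\operatorname{dist}(x,Z_n)/e)^{\Lambda_n(x)}$ outside $Z_n$. Constants may depend on $h$, but never on $x$ or $n$. Test families depend on neither $h$ nor $q$.

**Theorem 5.1.** *For every $\lambda>1$ there is a test family $\mathcal F$ such that $\sup_V\Lambda_n\lesssim\lambda^n$ for every $\mathcal F$-proper $h$.*

The proof is by induction on $m$. For $m=0$, take for $\mathcal F$ all the points of $V$. From now on, assume the theorem in dimension less than $m$.

**Lemma 5.2.** *There are $\kappa\ge1$ and a subvariety $\Sigma$ of dimension less than $m$, both independent of $h$, such that*
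$$s_n(fx)\le\kappa\,s_{n+1}(x),\qquad s_n(fx)\le s_{n+1}(x)+\kappa\big(1+|\log\operatorname{dist}(x,\Sigma)|\big).$$
*In particular, $\Lambda_{n+1}(x)\le\kappa\Lambda_n(fx)$, and each $\Lambda_n$ is bounded.*

*Proof.* Since $V$ is normal, $f$ is open. So $\operatorname{dist}(x,f^{-1}(y))$ is continuous in $(x,y)$, and Łojasiewicz's inequality gives
$$\operatorname{dist}(x,f^{-1}(y))^C\le C\operatorname{dist}(fx,y).$$

Choose $\Sigma$ so that, outside it, $f$ is a local biholomorphism between smooth points. Consider the supremum of $\operatorname{dist}(x,f^{-1}(y))/\operatorname{dist}(fx,y)$ over $y\ne fx$ and $\operatorname{dist}(x,\Sigma)\ge\tau$. It is a finite, monotone, semialgebraic function of $\tau\in(0,1]$, hence at most $C\tau^{-C}$.

Apply both bounds to a point $y\in Z_n$ nearest to $fx$; the case $Z_n=\varnothing$ is trivial. Finally, $\Lambda_0$ is bounded by Łojasiewicz's inequality. ∎

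The next lemma is a variant of the results on cocycles in [D09].

**Lemma 5.3.** *For every subvariety $\Sigma$ and $\varepsilon>0$, there are $c\geq0$ and a subvariety $E$ with $f(E)\subset E$ and $\dim E\le\dim\Sigma$, such that*
$$\#\{0\le i<n:f^ix\in\Sigma\}\le\varepsilon n+c\qquad\text{whenever }f^nx\notin E.$$

*Proof.* We use induction on $\dim\Sigma$, the empty case being trivial. We may assume that $\Sigma$ is irreducible. If it is periodic, let $E$ be its orbit. Otherwise, take $N\ge2/\varepsilon$. The set $\Sigma':=\Sigma\cap\bigcup_{i=1}^Nf^{-i}(\Sigma)$ has smaller dimension. Visits to $\Sigma\setminus\Sigma'$ are more than $N$ steps apart, so there are at most $\varepsilon n/2+1$ of them. Apply the induction hypothesis to $\Sigma'$ and $\varepsilon/2$. ∎

### 5.2. Near an invariant subvariety

**Proposition 5.4.** *Let $E\subset V$ be a subvariety with $f(E)\subset E$ and $\dim E<m$, and let $\lambda>1$. There is a test family $\mathcal F$ such that, for every $\mathcal F$-proper $h$, there is $C$ with*
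$$\Lambda_n(x)\le C\lambda^n\qquad\text{whenever }\operatorname{dist}(x,E)<\exp(-C\lambda^n).$$

*Proof.* We use induction on $j=\dim E$, the empty case being vacuous. Let $A\geq1$ be a Lipschitz constant of $f$. By Lemma 5.2, we may ignore finitely many $n$, and replace $(x,n)$ by $(f^ix,n-i)$ for bounded $i$.

The decreasing sequence $f^i(E)$ stabilizes, so we may assume $f(E)=E$. Then $f$ permutes the components of $E$. The statement is stable under finite unions, so we may assume that $E$ has pure dimension $j$. Fix $\mu>1$ with $\mu^{2m}\le\lambda$. Below, each $C_i$ is large in terms of the previous constants, and $C$ is chosen last.

*Step 1: the test family and a reduction.* Take generic homogeneous polynomials $\psi=(\psi_1,\dots,\psi_{m-j})$ of large degree vanishing on $E$. Their zero set in $V$ has dimension $j$. Write it as $E\cup E^\sharp$, where $E^\sharp$ is the union of the other components. The subvariety
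$$E':=\{y\in E:f^iy\in E^\sharp\text{ for all }i\ge0\}$$
satisfies $f(E')\subset E'$ and $\dim E'<j$. By Noetherianity, the conditions with $i<N$ define it, for some $N$. Łojasiewicz's inequality gives
$$\operatorname{dist}(y,E')^{C_0}\le C_0\max_{i<N}\operatorname{dist}(f^iy,E^\sharp)\qquad\text{for }y\in E.\tag{5.1}$$

Let $\mathcal F$ consist of:

- the components of $E$;
- the family given by the present proposition for $(E',\mu)$;
- the images of the family given by Theorem 5.1, with rate $\mu$, for the lift of $f$ to the normalization of $E$.

Let $h$ be $\mathcal F$-proper. If $j<q$, then $h$ has no zero on $E$. Since $\operatorname{dist}(f^nx,E)\le A^n\exp(-C\lambda^n)$ is small, $\Lambda_n(x)$ is bounded. So assume $j\ge q$.

Put $W:=E\cap Z_n$. The normalization map is finite and Lipschitz, so Theorem 5.1 on the normalization yields
$$|h(f^nz)|\ge\big(\operatorname{dist}(z,W)/C_1\big)^{C_1\mu^n}\qquad\text{for }z\in E.\tag{5.2}$$

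Let $y\in E$ be nearest to $x$. If $\operatorname{dist}(y,E')<\exp(-C_2\mu^n)$, the proposition for $E'$ applies to $x$. Otherwise, by (5.1), one of the first $N$ iterates of $y$ is at distance at least $\exp(-C_3\mu^n)$ from $E^\sharp$. Replace $x$ and $y$ by the corresponding iterates and adjust the constants. We may then assume that
$$\operatorname{dist}(y,E^\sharp)\ge\exp(-C_3\mu^n),\qquad\operatorname{dist}(x,y)\le A^N\exp(-C\lambda^n).$$

*Step 2: a generic slice.* After a unitary change of coordinates, work in a standard affine chart centred at $y$, with balls $\mathbb B(\cdot)$. All comparison constants are uniform in $y$. Put $r:=\exp(-C_4\mu^n)$. Then $V\cap\mathbb B(10r)$ misses $E^\sharp$. Its image under $f^n$ is so small that $\mathcal L$ has a frame there of norm between $1/2$ and $2$. In this frame, $h\circ f^n$ is a holomorphic map
$$g:V\cap\mathbb B(10r)\to\mathbb C^q,\qquad|g|\asymp|h\circ f^n|.$$

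Since $f$ is finite and $h$ is $\mathcal F$-proper, $W$ is empty or of pure dimension $w:=j-q$. Its degree is at most the intersection number of $E$ with $q$ copies of $(f^n)^*\mathcal L$ and $w$ hyperplanes. As $f^*$ acts linearly on $H^2(V,\mathbb R)$, we have $\deg W\le A^{n+1}$ after increasing $A$. Put $\tau:=crA^{-n-1}$, with $c>0$ small.

We claim that there are $r'\in[r,2r]$ and linear forms $l=(l_1,\dots,l_w)$ of norm 1 such that
$$\text{no }z\in W\text{ satisfies both }\big||z|-r'\big|\le\tau\text{ and }|l(z)|\le\tau.\tag{5.3}$$
By Lelong's inequalities, a maximal $\tau$-separated subset of $W\cap\mathbb B(3r)$ has $\lesssim A^{n+1}(r/\tau)^{2w}$ points. Choose $r'$ and the $l_i$ uniformly and independently. For a given point $z$, the probability that $||z|-r'|\le2\tau$ and $|l(z)|\le(1+w)\tau$ is $\lesssim(\tau/r)^{2w+1}$. The sum of these probabilities over the separated set is $\lesssim c$. This proves the claim for $c$ small.

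*Step 3: a covering of small degree.* Consider the bounded holomorphic map
$$\Psi:=(g,\psi,l):V\cap\mathbb B(10r)\to\mathbb C^q\times\mathbb C^{m-j}\times\mathbb C^{j-q}=\mathbb C^m,$$
and put $\varepsilon:=\exp(-C_5\mu^{2n})$. We claim that $|\Psi|\ge\varepsilon$ on $V\cap\partial\mathbb B(r')$.

Suppose that $|\Psi(z)|<\varepsilon$ at such a point $z$. Łojasiewicz's inequality for $\psi$ gives $z'\in E\cup E^\sharp$ with $|z-z'|\lesssim\varepsilon^{\gamma}$, for a fixed $0<\gamma\le1$. For $C_5$ large, this distance is much smaller than $\tau$. So $z'\in E$, and $\operatorname{dist}(z',W)\gtrsim\tau$ by (5.3). Since $|\log\tau|\lesssim\mu^n$, inequality (5.2) gives
$$|h(f^nz')|\ge\exp(-C'\mu^{2n}),$$
with $C'$ independent of $C_5$. On the other hand,
$$|h(f^nz')|\lesssim|g(z)|+A^n|z-z'|\lesssim A^n\varepsilon^\gamma.$$
This is a contradiction for $C_5$ large, and the claim follows.

Hence $\Psi$ is proper from $U:=\{z\in V\cap\mathbb B(r'):|\Psi(z)|<\varepsilon\}$ to the ball of radius $\varepsilon$ in $\mathbb C^m$. Its fibres are compact analytic subsets of a ball, so they are finite. If $U$ is non-empty, $\Psi|_U$ is therefore a ramified covering, of some degree $\nu$.

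Put $v:=\frac12\log(|\Psi|^2+\varepsilon^2)$. The Chern–Levine–Nirenberg inequality on $V$ gives
$$2^{-m}\nu=\int_U(dd^cv)^m\lesssim\|v\|_\infty^m\,r^{-2m}\operatorname{vol}(V\cap\mathbb B(4r))\lesssim|\log\varepsilon|^m\lesssim\mu^{2mn}.\tag{5.4}$$

*Step 4: conclusion.* The map $(\psi,l)$ vanishes at $y$, and $\lambda\ge\mu^2$. So, for $C$ large, $x\in\mathbb B(r)$ and $|(\psi,l)(x)|<\varepsilon/4$. If $|g(x)|\ge\varepsilon/4$, then $\Lambda_n(x)\lesssim|\log\varepsilon|\lesssim\lambda^n$. Otherwise $x\in U$. The points $a:=\Psi(x)$ and $a':=(0,\psi(x),l(x))$ then have norm less than $\varepsilon/2$, and $|a-a'|=|g(x)|$.

For a linear form $\xi$ of norm 1, define
$$P_\xi(b):=\prod_{z\in U,\ \Psi(z)=b}\xi(z-x),$$
counting multiplicities. This function is holomorphic for $|b|<\varepsilon$, is bounded by 1, and vanishes at $a$. Cauchy's estimate gives $|P_\xi(a')|\lesssim|g(x)|/\varepsilon$.

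The average of $\log|\xi(z-x)|$ over $\xi$ is $\log|z-x|$ minus a constant. The $\nu$ preimages of $a'$ all lie in $Z_n$. Averaging $\log|P_\xi(a')|$ thus gives
$$-\log|g(x)|\lesssim\nu\,s_n(x)+|\log\varepsilon|.$$
By (5.4), $\Lambda_n(x)\lesssim\mu^{2mn}\le\lambda^n$, with an implicit constant independent of $C$. ∎

### 5.3. Proofs of Theorems 5.1 and 1.3

*Proof of Theorem 5.1.* Let $\kappa$ and $\Sigma$ be as in Lemma 5.2. Choose $\mu>1$ and $\varepsilon>0$ with $\mu^3\le\lambda$ and $\kappa^{2\varepsilon}\le\mu$. Let $E$ and $c$ be given by Lemma 5.3, and fix an integer $N>c/\varepsilon$.

Let $I\subset\{0,\dots,N-1\}$ have more than $2\varepsilon N$ elements. Then $\max_{i\in I}\operatorname{dist}(f^ix,\Sigma)$ vanishes only when $f^Nx\in E$. By Łojasiewicz's inequality, for every $x$, all but at most $2\varepsilon N$ indices $i<N$ therefore satisfy
$$\operatorname{dist}(f^Nx,E)^C\le C\operatorname{dist}(f^ix,\Sigma).$$
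Use the second inequality of Lemma 5.2 at these indices and the first one at the others. We get
$$s_n(f^Nx)\le\mu^Ns_{n+N}(x)+C\big(1+|\log\operatorname{dist}(f^Nx,E)|\big).\tag{5.5}$$

Let $\mathcal F$ and $C_0$ be given by Proposition 5.4 for $(E,\mu)$. Fix $n$ and $x\notin Z_n$. Let $J\ge0$ be the largest integer such that $JN\le n$ and
$$\operatorname{dist}(f^{iN}x,E)\ge\exp(-C_0\mu^n)\qquad\text{for }1\le i\le J.$$
Applying (5.5) $J$ times gives $s_{n-JN}(f^{JN}x)\lesssim\mu^{2n}s_n(x)$. Hence
$$\Lambda_n(x)\lesssim\mu^{2n}\Lambda_{n-JN}(f^{JN}x).$$
If $n-JN<N$, the last factor is bounded. Otherwise Proposition 5.4 applies to $f^{(J+1)N}x$, and Lemma 5.2 bounds the last factor by $\kappa^NC_0\mu^n$. In both cases $\Lambda_n(x)\lesssim\mu^{3n}\le\lambda^n$. ∎

*Proof of Theorem 1.3.* A surjective endomorphism of $X$ is finite, so $f^{-1}$ is a holomorphic correspondence. Fix $1<\mu<\lambda$. Let $\mathcal F$ consist of $X$ and the family given by Theorem 5.1 with rate $\mu$.

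Take generic homogeneous polynomials $h_1,\dots,h_q$ of large degree vanishing on $H$. Then $h$ is $\mathcal F$-proper. Indeed, let $E\in\mathcal F$ and $i<q$. By induction, the components of $E\cap\{h_1=\dots=h_i=0\}$ have dimension $\dim E-i$. They are not contained in $H$, so $h_{i+1}$ vanishes identically on none of them. In particular, with $p=k+1-q$, the set $Z_n$ has pure dimension $p-1$ and volume at most $C^{n+1}$.

Put $Q:=(f^n)_*\omega^p$ and $\sigma:=\sigma([H],Q)$. The current
$$\Xi:=(\Pi_2)_*(\Omega^{k-1}\wedge\Pi_1^*[H])$$
is positive, closed, of bidimension $(p,p)$, and smooth outside $H$. The current $Q$ has no mass on $H$. If $(x,y)\in H\times X$ and $u(x,y)<-t$, then $|h(y)|\le Ce^{-t}$. Therefore
$$\sigma\{u<-t\}\le\int_{\{|h|\le Ce^{-t}\}\setminus H}\Xi\wedge Q\le\int_{\{|h\circ f^n|\le Ce^{-t}\}}(f^n)^*\Xi\wedge\omega^p.$$

By Theorem 5.1, the last domain lies within distance $\tau:=C\exp(-t/(C\mu^n))$ of $Z_n$. By Lelong's inequalities, it is covered by at most $C^{n+1}\tau^{-2(p-1)}$ balls of radius $2\tau$. In each of them $(f^n)^*\Xi$ has mass at most $C^{n+1}\tau^{2p}$. So, for some $A$,
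$$\sigma\{u<-t\}\le A^{n+1}\exp(-t/(A\mu^n)).$$

Take $t=C(n+1)\mu^n$ with $C$ large. Then
$$\mathcal E_t([H],Q)=t\,\sigma\{u<-t\}+\int_t^\infty\sigma\{u<-s\}\,ds$$
decays at any prescribed exponential rate. By (2.5), $\mathcal E([H],Q)\preceq(\mu d_{q-1})^n$. Lemma 4.1 gives the first assertion.

On $\mathbb P^k$ with the Fubini–Study form, $d_{q-1}=d^{q-1}$ and $\alpha_H=\deg(H)\,\omega^q$. By (2.1)–(2.3), $\|d^{-qn}(f^n)^*\omega^q-T^q\|_{-2}\preceq d^{-n}$. The second assertion follows. ∎

## 6. Examples

**Example 6.1 (the exponent in Theorem 1.1).** Let $a>b\ge2$, and let $g$ be the correspondence $z\mapsto w$ on $\mathbb P^1$ given by $w^b=z^a+3z$. Its degrees are $d_0=b$ and $d_1=a$. We have $\ell_1(g)\le b$, and the branches of $g^n$ have size $|z|^{1/b^n}$ near 0. So $\ell(g)=b$. Let $\mu$ be its Green probability measure. It satisfies $g^*\mu=a\mu$ and has no atoms, and its support is backward invariant.

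Let $w$ be a point of the support of least modulus. The product of its $a$ preimages has modulus $|w|^b$. So $|w|^a\le|w|^b$, and $|w|\le1$. By Rouché's theorem, every point $w$ of the closed unit disc $\overline{\mathbb D}$ has a preimage $z\in\mathbb D$, and $|z|\le|w|^b/2$. Hence $\mu(\overline{\mathbb D})>0$. Defining $\tau_n$ by $\tau_n^2=2^{-b^{n-1}}$, we also get
$$\mu\{|z|\le\tau_n^2\}\ge a^{-n}\mu(\overline{\mathbb D}).$$

Put $\varphi_n:=\log^+(\tau_n/|z|)$ and $R_n:=dd^c\varphi_n$. This is the uniform probability measure on $\{|z|=\tau_n\}$ minus $\delta_0$. So $\|R_n\|_*\le2$ and $\|R_n\|_{-2}\lesssim\tau_n$. With $\omega$ of mass 1, and for $n$ large,
$$\mathcal U_\mu(R_n)=\langle\mu-\omega,\varphi_n\rangle\gtrsim(b/a)^n\asymp|\log\tau_n|^{-r_0},\qquad r_0:=\frac{\log(a/b)}{\log b}.$$
Thus $\mathcal U_\mu$ is not $\log^r$-continuous for any $r>r_0$.

For general $k$ and $q$, take $f=(g,\dots,g)$ on $(\mathbb P^1)^k$. Then $d_q/d_{q-1}=a/b$ and $\ell(f)=b$. The product of $q$ copies of $\mu$, in the first $q$ variables, is a Green current. Its super-potential takes the value $\mathcal U_\mu(R_n)$ at $R_n(z_1)\wedge\omega(z_{q+1})\wedge\dots\wedge\omega(z_k)$. So the same conclusion holds.

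**Example 6.2 (the threshold in Theorem 1.2(1)).** The map $f=[z_0^d:\dots:z_k^d]$ has $\ell(f^{-1})=d=d_q/d_{q-1}$ for every $q$. The current of a coordinate subspace of codimension $q$ is fixed by $d^{-q}f^*$ and differs from $T^q$. So the strict inequality in Theorem 1.2(1) cannot be relaxed, and the bound in Corollary 4.2 is attained in every bidegree.

Now let $g$ be a rational map of degree $d\geq2$ without exceptional points. At most two points have local degree $d$, and they contain no cycle. So all local degrees of $g^3$ are less than $d^3$. The map $f=(g,\dots,g)$ on $(\mathbb P^1)^k$ thus satisfies $\ell(f^{-1})<d=d_q/d_{q-1}$, and our results apply. If $g$ has a fixed point of local degree at least $d^{1/k}$, then $\rho(f^{-n})\ge d^n$. In that case no iterate of $f$ satisfies the multiplicity hypotheses of [LV26a].

**Example 6.3 (the rate in Theorem 1.2(2)).** On a product of $k$ elliptic curves, let $f$ be multiplication by 2 on the first $q$ factors and its adjoint on the others. On $H^{0,0}$, $H^{1,0}$ and $H^{1,1}$ of a factor, the eigenvalues are $1,2,4$ in the first case and $4,2,1$ in the second. So the action is simple, with $d_q=4^k$ and $d_*=4^{k-1}$. There is also an eigenvalue $4^k/2$ in odd degree. Hence the class of $d_q^{-n}[\Gamma_n]-T^+\otimes T^-$ has a Künneth component of size $2^{-n}=(d_*/d_q)^{n/2}$.
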